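\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral multipliers and almost Gaussian estimates]{Spectral multipliers on manifolds with Euclidean volume growth and almost Gaussian heat kernel estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a doubling manifold, Gaussian or sub-Gaussian heat kernel bounds yield a Mikhlin--H\"ormander multiplier theorem. Such bounds are now known to be superfluous for the Riesz transform when $1<p\le2$. We show that for multipliers they cannot be dropped, and that the Gaussian bound cannot be relaxed by any factor $\theta(t)\to\infty$. We construct a manifold with bounded geometry and Euclidean volume growth which satisfies the Gaussian upper bound up to the factor $\theta(t)$, and which has every symmetric Markov semigroup as a scaling limit. On this manifold, for every $p\ne2$, uniform $L^p$ multipliers extend holomorphically to the largest sector allowed by general semigroup theory. Besides, the heat maximal operator is not of weak type $(1,1)$, and the optimal bound for $t\norm{\Delta e^{-t\Delta}}_{1\to1}$ is $\sqrt{\log\theta(t)}$.
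\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The multiplier theorems of Mikhlin and H\"ormander imply that a function $F(\Delta)$ of the Euclidean Laplacian is bounded on $L^p$, $1<p<\infty$, as soon as
\begin{equation}\label{Mik}
\sup_{\lambda>0}|\lambda^jF^{(j)}(\lambda)|<\infty,\qquad 0\le j\le J,
\end{equation}
for some $J$ larger than half the dimension. They were carried over to Lie groups of polynomial growth \cite{Al94} and later to metric measure spaces, where heat kernel estimates take the place of the Fourier transform. We refer to \cite{Ou05} for an account.

In \cite{DOS02}, Duong, Ouhabaz and Sikora proved such a theorem on doubling spaces, for self-adjoint operators whose heat kernel has a Gaussian or sub-Gaussian upper bound. Blunck \cite{Bl03} and Kunstmann and Uhl \cite{KU15} replaced the pointwise bound by $L^{p_0}-L^{p_0'}$ off-diagonal estimates and obtained the range $p_0<p<p_0'$. If $L^p$ is replaced by a Hardy space adapted to the operator, then the Davies--Gaffney estimate is enough \cite{DY11}, and this estimate holds on every complete manifold.

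Some $L^p$ results depend on volume growth alone. With bounded geometry and polynomial growth, the $L^p$ spectrum of $\Delta$ is independent of $p$ \cite{Stu93}, and symbols which are smooth at the origin are multipliers \cite{Ta89}. These results do not reach the dilation invariant condition \eqref{Mik} near $\lambda=0$.

With no geometric assumption, one has the theory of symmetric Markov semigroups \cite{St70,Cow83}. Its final form is due to Carbonaro and Dragi\v cevi\'c \cite{CD17}: $F$ is an $L^p$ multiplier if it is bounded and holomorphic in a sector of half-angle larger than
\begin{equation}\label{phi}
\phi_p=\arcsin|2/p-1|.
\end{equation}
Holomorphy is known to be necessary on non-compact symmetric spaces \cite{CS74}, and the angle $\phi_p$ is necessary for the Ornstein--Uhlenbeck operator \cite{HMM04}. These spaces are not doubling.

This leaves open whether the doubling property by itself improves on the general theory. The corresponding question for the Riesz transform with $1<p\le2$ has been answered. There the Gaussian bound of \cite{CD99} was first relaxed to a sub-Gaussian one \cite{CCFR17}, and all assumptions were recently removed by R.~Chen, Jiang, B.~Li and H.-Q.~Li \cite{CJLL26}. In this paper we show that the answer for multipliers is the opposite. Even with Euclidean volume growth, bounded geometry and an arbitrarily small loss in the Gaussian bound, $\Delta$ can behave as badly as any Markov generator.

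Slow diffusion also yields counterexamples in the work of L.~Chen \cite{Ch16}. On a manifold which is Gaussian at small scales and fractal at infinity, heat remains in a large ball of radius $r$ for a time $\rho(r)$ much longer than $r^2$. She showed that Hardy spaces must be scaled by $\rho$ in order to recover $L^p$, and she detected the failure of the scaling $r^2$ by letting the heat flow act on the cut-off function of a large ball. In her examples a single function $\rho$ governs the whole manifold, and the multiplier theorem survives. Our construction has a similar separation of two time scales, but we let the slow one vary from place to place. The manifold contains large cells joined by narrow necks. The widths of the necks are invisible to the volume growth, while they determine the slow exchange of heat between the cells, which we can therefore prescribe. The approximation of a graph Laplacian by manifolds with narrow passages goes back to Colin de Verdi\`ere \cite{CdV87}. The point here is to achieve it for all graphs within one manifold, with uniform control of the volume and of the heat kernel.

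In Section 3, we build a block of cells whose heat flow imitates a given finite Markov chain, with an explicit error. In Section 4, we attach a sequence of blocks to $\R^n$ and check the geometric and heat kernel estimates. In Section 5, we apply the construction to spectral multipliers, to the heat maximal operator and to the time derivative of the semigroup on $L^1$.

\medskip
\noindent{\bf Notation.} We write $u\lesssim v$ or $u=O(v)$ when $|u|\le Cv$, and $u\simeq v$ when the inequality holds in both directions. In Sections 2 to 4 the constants depend only on the dimension. The mean of $f$ over a set or a sphere $A$ is $f_A$. For an operator on $L^2$, the norm $\norm{\cdot}_{p\to p}\in[0,\infty]$ is computed on $L^2\cap L^p$.

\subsection{The setting}
Let $M$ be a complete connected Riemannian manifold with distance $d$ and measure $\mu$, and put $V(x,r)=\mu(B(x,r))$. Let $\Delta$ be the non-negative Laplace--Beltrami operator and $p_t$ its heat kernel. Bounded geometry means bounded sectional curvature and positive injectivity radius. The doubling property and the Gaussian upper bound read
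\begin{gather}
V(x,2r)\lesssim V(x,r),\tag{$D$}\label{D}\\
p_t(x,y)\lesssim\frac1{V(x,\sqrt t)}\exp\Big(-\frac{d^2(x,y)}{5t}\Big).\tag{$U\!E$}\label{UE}
\end{gather}
Together they have three standard consequences (see \cite{DOS02,Ou05}):
\begin{itemize}
\item[(I)] for some $J$, condition \eqref{Mik} implies that $F(\Delta)$ is bounded on $L^p$, $1<p<\infty$;
\item[(II)] the operator $f\mapsto\sup_{t>0}|e^{-t\Delta}f|$ is of weak type $(1,1)$;
\item[(III)] $\sup_{t>0}t\norm{\Delta e^{-t\Delta}}_{1\to1}<\infty$.
\end{itemize}
Our question is whether \eqref{UE} can be omitted in any of these, or at least weakened to
\begin{equation}\tag{$U\!E^\theta$}\label{UEt}
p_t(x,y)\lesssim\frac{\theta(t)}{V(x,\sqrt t)}\exp\Big(-\frac{d^2(x,y)}{5t}\Big)
\end{equation}
for some $\theta$ tending to infinity.

\subsection{Definitions}

\begin{defn}
A continuous, non-decreasing and unbounded function $\theta:(0,\infty)\to[2,\infty)$ is \emph{admissible} if $\theta(t)\le1+t$ and $\theta(t^2)\le\theta(t)^2$ for $t\ge1$.
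\end{defn}

Examples are given by $1+t^\eps$, $0<\eps\le1$, and by $2+\log t$, for $t\ge1$. The second inequality holds whenever $\log\theta(e^u)$ is concave for $u\ge0$, so admissible functions may grow as slowly as one wishes.

By a \emph{symmetric Markov generator} we mean a non-negative self-adjoint operator $L$ on a separable space $L^2(X,\nu)$, with $\nu$ $\sigma$-finite, such that $e^{-\tau L}$ preserves positivity and $e^{-\tau L}1=1$.

\begin{defn}\label{univ}
The manifold $M$ is \emph{universal} if the following holds. Let $L$ be a symmetric Markov generator, and let $(A_i)$ be a finite family of disjoint subsets of $X$ of finite positive measure. Then there are $t_k\to\infty$, $v_k>0$ and, for each $k$, disjoint sets $A_{i,k}\subset M$ of finite measure such that
\begin{equation}\label{limit}
\lim_{k\to\infty}v_k^{-1}\langle e^{-\tau t_k\Delta}\one_{A_{i,k}},\one_{A_{j,k}}\rangle=\langle e^{-\tau L}\one_{A_i},\one_{A_j}\rangle
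\end{equation}
for all $i,j$ and all $\tau\ge0$.
\end{defn}

\subsection{Main results}
We begin with the existence of universal manifolds.

\begin{thm}\label{main}
Let $n\ge3$ and let $\theta$ be admissible. There is a universal manifold $M$ of dimension $n$ with bounded geometry which satisfies \eqref{UEt} and
\[
V(x,r)\simeq r^n,\qquad x\in M,\ r>0.
\]
\end{thm}

For $\theta(t)=2+\log t$, this manifold also satisfies the on-diagonal sub-Gaussian bound $p_{\rho(r)}(x,x)\lesssim1/V(x,r)$ with $\rho(r)=\max(r^2,r^m)$, for every $m>2$.

Universality determines the angle of the functional calculus.

\begin{thm}\label{mult}
Let $M$ be universal and let $1\le p<\infty$, $p\ne2$. Let $F$ be bounded on $[0,\infty)$ and continuous on $(0,\infty)$, and assume that
\[
B=\limsup_{t\to\infty}\norm{F(t\Delta)}_{p\to p}<\infty.
\]
Then $F|_{(0,\infty)}$ extends holomorphically to the sector $\{|\arg z|<\phi_p\}$, and $|F|\le B$ there.
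\end{thm}

For $1<p<\infty$, no larger angle can appear on any manifold, by \cite{CD17}. In particular (I) fails for every $p\neq2$ and every $J$.

\begin{cor}\label{cor}
Let $M$ be universal and let $1\le p<\infty$, $p\ne2$.
\begin{enumerate}
\item $\norm{\Delta^{i\gamma}}_{p\to p}\ge e^{\phi_p|\gamma|}$ for all real $\gamma$.
\item The semigroup $e^{-z\Delta}$ is unbounded on $L^p$ along every ray with $\pi/2-\phi_p<|\arg z|\le\pi/2$.
\item For no $\alpha>0$ are the means $(1-t\Delta)_+^\alpha$, $t>0$, uniformly bounded on $L^p$.
\item There is a smooth function $F$, independent of $p$, which satisfies \eqref{Mik} for every $J$ and for which $F(\Delta)$ is unbounded on $L^p$.
\end{enumerate}
\end{cor}

Property (II) fails as well, although the Hardy--Littlewood maximal operator is of weak type $(1,1)$ on the manifold of Theorem \ref{main}.

\begin{thm}\label{max}
On a universal manifold, $f\mapsto\sup_{t>0}|e^{-t\Delta}f|$ is not of weak type $(1,1)$.
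\end{thm}

Finally, we determine exactly how much of (III) survives.

\begin{thm}\label{time}
\begin{enumerate}
\item Let $M$ be complete, $n,t>0$ and $\Theta\ge2$. Assume that, for all $x\in M$, $V(x,r)\le C_0r^n$ for $r\ge\sqrt t$ and $p_s(x,x)\le\Theta s^{-n/2}$ for $0<s\le2t$. Then
\[
t\norm{\Delta e^{-t\Delta}}_{1\to1}\le C(n,C_0)\sqrt{\log\Theta}.
\]
\item The manifold of Theorem \ref{main} can be chosen so that
\[
0<\limsup_{t\to\infty}\frac{t\norm{\Delta e^{-t\Delta}}_{1\to1}}{\sqrt{\log\theta(t)}}<\infty.
\]
\end{enumerate}
\end{thm}

\begin{rem}
If $M$ has bounded geometry and $V(x,r)\lesssim r^n$ for $r\ge1$, where $n\ge\dim M$, then (1) applies for $t\ge1$ with $\Theta\simeq t^{n/2}$. Hence $\norm{\Delta e^{-t\Delta}}_{1\to1}\lesssim\sqrt{\log t}/t$ for $t\ge2$. Taking $\theta(t)=1+t$ in (2) shows that this rate is optimal.
\end{rem}

\begin{rem}
We have not seen our question stated as a formal conjecture, and we know of no earlier doubling manifold on which one of (I)--(III) was shown to fail. We do not treat dimension two, and we do not decide whether an individual imaginary power $\Delta^{i\gamma}$ can fail to be of weak type $(1,1)$.
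\end{rem}

\section{Preliminaries}

\subsection{Two facts about the heat semigroup}
The following results hold on every complete manifold.

\begin{lem}[{\cite[Theorem 1.1]{Gr97}}]\label{Gr}
Assume that $p_s(x,x)\le\Theta s^{-n/2}$ for all $x\in M$ and $0<s\le t$. Then
\[
p_s(x,y)\le C_n\Theta s^{-n/2}\exp\Big(-\frac{d^2(x,y)}{5s}\Big),\qquad x,y\in M,\ 0<s\le t.
\]
\end{lem}

\begin{lem}[\cite{LP95}]\label{LP}
Let $1<p<\infty$. The semigroup $e^{-z\Delta}$ is holomorphic and contractive on $L^p$ in the sector $|\arg z|<\pi/2-\phi_p$. Hence, by Cauchy's formula,
\[
\norm{t\Delta e^{-t\Delta}}_{p\to p}\le1/\cos\phi_p=\tfrac12\sqrt{pp'}.
\]
\end{lem}

\subsection{Necks and cells}
Fix $n\ge3$ and a smooth even function $\psi$ on $\R$ such that $1+|r|\le\psi(r)\le2(1+|r|)$, with $\psi(r)=1+|r|$ for $|r|\ge1$. For $\eps>0$, equip $\R\times\mathbb S^{n-1}$ with the metric
\[
g_\eps=dr^2+\eps^2\psi(r/\eps)^2d\omega^2,
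\]
whose curvature is $O(\eps^{-2})$. The coordinate $x=(\eps+|r|)\omega$ identifies each half $\{\pm r\ge0\}$ with $\{|x|\ge\eps\}\subset\R^n$. There $g_\eps$ lies between the flat metric and four times the flat metric, and it is flat for $|x|\ge2\eps$.

Put $\delta=1/(100n)$ and let $0<\eps\le\delta/2$. To join two flat manifolds by a \emph{neck of radius $\eps$} is to remove a flat ball of radius $\delta$ from each and to insert the \emph{collar} $\{|r|\le\delta-\eps\}$. The sphere $\{r=0\}$ is the \emph{waist}, and the two boundary spheres $\Sigma_\pm$ of the collar are the \emph{mouths}. The \emph{conductance} of the neck is
\[
c(\eps)=|\mathbb S^{n-1}|\Big(\int_{|r|\le\delta-\eps}\big(\eps\psi(r/\eps)\big)^{1-n}dr\Big)^{-1}\simeq\eps^{n-2}.
\]
It is continuous in $\eps$, so it takes every value in $(0,c_0]$, where $c_0=c(\delta/2)$.

Let $h$ be the radial harmonic function on the collar which equals $0$ on $\Sigma_-$ and $1$ on $\Sigma_+$. Then $h'=c(\eps)|\mathbb S^{n-1}|^{-1}(\eps\psi(r/\eps))^{1-n}$, and integration in $r$ gives
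\begin{equation}\label{flux}
\int_{\rm collar}\nabla h\cdot\nabla u\,d\mu=c(\eps)(u_{\Sigma_+}-u_{\Sigma_-}),\qquad u\in H^1.
\end{equation}
In particular $h$ has energy $c(\eps)$, and
\begin{equation}\label{res}
|u_{\Sigma_+}-u_{\Sigma_-}|\le c(\eps)^{-1/2}\norm{\nabla u}_{L^2({\rm collar})}.
\end{equation}

Mark $2n+1$ points at mutual distances at least $10\delta$ on the flat torus $\R^n/\mathbb Z^n$. Attach necks at some of these points and cut along their waists. The resulting piece is called a \emph{cell}. Thus a cell is a torus with small round holes, and its metric is comparable to the flat one.

\begin{lem}\label{cell}
Let $P$ be a cell, $\Sigma\subset P$ a mouth and $f\in H^1(P)$. Uniformly in the radii of the necks,
\begin{gather}
\norm{f-f_P}_{L^2(P)}+|f_\Sigma-f_P|\lesssim\norm{\nabla f}_{L^2(P)},\label{poinc}\\
\norm f_{L^2(P)}^2\lesssim r^2\norm{\nabla f}_{L^2(P)}^2+r^{-n}\norm f_{L^1(P)}^2,\qquad0<r\le1.\label{nash}
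\end{gather}
Moreover, \eqref{nash} holds for all $r>0$ if $P$ is the complement in $\R^n$ of a locally finite family of balls whose doubles are disjoint.
\end{lem}

\begin{proof}
We may use the flat metric. Let $\{|x|<\eps\}$ be a hole and $A=\{\eps<|x|<2\eps\}$. Fix a smooth function $\chi$ with $\chi=0$ on $[0,1/2]$ and $\chi(1)=1$, and extend $f$ into the hole by
\[
f_A+\chi(|x|/\eps)\big(f(\eps^2x/|x|^2)-f_A\big).
\]
By scaling and the Poincar\'e inequality on $A$, the $L^1$ norm and the energy of the extension in the hole are bounded by those of $f$ on $A$. It remains to apply the Poincar\'e, trace and Nash inequalities on the torus, or the Nash inequality on $\R^n$.
\end{proof}

By \eqref{res} and \eqref{poinc}, two cells joined by a neck of conductance $c$ satisfy
\begin{equation}\label{adj}
|f_P-f_{P'}|\lesssim c^{-1/2}\norm{\nabla f}_{L^2(P\cup P')}.
\end{equation}

\subsection{Approximation by finite Markov chains}
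A \emph{chain} will be an operator
\[
Qa(i)=\sum_{j\ne i}q_{ij}\big(a(i)-a(j)\big)
\]
on $\{1,\dots,N\}$ with the counting measure, where $N\ge3$ and $q_{ij}=q_{ji}\ge0$. It is \emph{rational} if all $q_{ij}$ are rational.

\begin{lem}\label{approx}
Let $L$ and $(A_i)$ be as in Definition \ref{univ}, and let $\eta>0$. There are a rational chain $Q$, disjoint sets $I_i\subset\{1,\dots,N\}$ and $\lambda>0$ such that
\[
\big|\lambda\langle e^{-\tau Q}\one_{I_i},\one_{I_j}\rangle-\langle e^{-\tau L}\one_{A_i},\one_{A_j}\rangle\big|\le\eta,\qquad0\le\tau\le1/\eta.
\]
\end{lem}

\begin{proof}
By the spectral theorem, we may replace $L$ by $L_h=(I-e^{-hL})/h$ for a small $h>0$.

Choose an increasing sequence of subspaces of $L^2(X)$ with dense union, each containing the functions $\one_{A_i}$ and spanned by the indicators of finitely many disjoint sets $B_a$ of positive measure. For one such subspace, let $\Pi$ be the orthogonal projection onto it, let $Y=\bigcup B_a$, and put
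\[
L'f=h^{-1}\Pi\big[(e^{-hL}\one_Y)\Pi f-e^{-hL}\Pi f\big].
\]
Along the sequence, $\Pi\to I$ strongly and $e^{-hL}\one_Y\uparrow1$ almost everywhere. Hence $L'\to L_h$ strongly. Since $\norm{L'}\le2/h$, the semigroups converge strongly, locally uniformly in $\tau$. So we may replace $L_h$ by $L'$. On the range of $\Pi$,
\[
L'f(a)=\nu_a^{-1}\sum_bw_{ab}\big(f(a)-f(b)\big),\qquad \nu_a=\nu(B_a),\quad w_{ab}=h^{-1}\langle e^{-hL}\one_{B_a},\one_{B_b}\rangle.
\]
After a small perturbation, all $\nu_a$ and $w_{ab}$ are rational. Write $\nu_a=\lambda n_a$ with integers $n_a\ge3$. Replace $a$ by $n_a$ copies, and give each pair formed by a copy of $a$ and a copy of $b\neq a$ the rate $w_{ab}/(\lambda n_an_b)$. On functions which are constant on each set of copies, the resulting chain acts as $L'$. We let $I_i$ consist of the copies of those $a$ with $B_a\subset A_i$.
\end{proof}

\section{The slow dynamics of a block}

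\subsection{Construction of a block}
Let $Q$ be a chain on $N$ points. Put $K=N(1+\max q_{ij})$, and let $T\ge C_1K$, where $C_1=C_1(n)$ is large.

Take one torus for each vertex of the box $\{1,\dots,N\}^n$, and join two tori by a neck whenever their vertices are neighbours. The torus at $(N,\dots,N)$ carries one more neck, the \emph{outer neck}, which will lead to the rest of the manifold. The union $\Omega$ of the $N^n$ cells is the \emph{block}.

It remains to choose the conductances. Omitting the last $n-3$ coordinates, which we set equal to $1$, let
\[
S_i=\{(a,i,1):1\le a\le N\}\cup\{(i,a,2):1\le a\le N\},\qquad1\le i\le N.
\]
These sets are disjoint, and none contains $(N,\dots,N)$. Each spans a tree with $2N$ vertices, made of a row and a column which are linked above $(i,i)$. For $i<j$, the edge $e_{ij}$ from $(j,i,1)$ to $(j,i,2)$ joins $S_i$ to $S_j$. Let $m_N\simeq N$ be the volume of $2N$ tori joined along a tree by necks of radius $\delta/2$. We prescribe the necks as follows:
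\begin{itemize}
\item an edge inside one of the sets $S_i$ has radius $\delta/2$, hence conductance $c_0$;
\item the edge $e_{ij}$ has conductance $m_Nq_{ij}T^{-1}+T^{-2}$;
\item all other necks, including the outer one, have conductance $T^{-2}$.
\end{itemize}
For large $C_1$, all these values lie in $[T^{-2},c_0]$.

Let $U_i$ be the union of the cells indexed by $S_i$. At most $4nN$ necks leave $U_i$, and each has conductance $O(K/T)$. Each changes the volume of $U_i$ by $O(\eps^n)=O(c(\eps))$, so
\begin{equation}\label{vol}
|\mu(U_i)/m_N-1|\lesssim K/T.
\end{equation}

\subsection{Heat flow on a block}
The next estimate is independent of what lies beyond the outer neck.

\begin{prop}\label{block}
Assume that the block is part of a complete manifold. Then, for all $i,l$ and $\tau\ge0$,
\[
\big|m_N^{-1}\langle e^{-\tau T\Delta}\one_{U_l},\one_{U_i}\rangle-e^{-\tau Q}(i,l)\big|\lesssim K^3(1+\tau)T^{-1/2}.
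\]
\end{prop}

\begin{proof}
On the collar of each neck leaving $U_i$, let $h_i$ be the radial harmonic function which equals $1$ on the mouth in $U_i$ and $0$ on the other mouth. Elsewhere put $h_i=\one_{U_i}$. Then $h_i$ is Lipschitz and supported in $\Omega$, and $\norm{\nabla h_i}_2^2\lesssim NK/T$. On each cell, $h_i-\one_{U_i}$ vanishes on the mouths. Hence \eqref{poinc} gives
\begin{equation}\label{hi}
\norm{h_i-\one_{U_i}}_2\lesssim KT^{-1/2}.
\end{equation}

Let $u\in H^1$. By \eqref{flux},
\[
\int\nabla h_i\cdot\nabla u\,d\mu=\sum_ec_e\,(u_{e,\rm in}-u_{e,\rm out}),
\]
where $e$ runs over the necks leaving $U_i$, $c_e$ is the conductance, and $u_{e,\rm in}$, $u_{e,\rm out}$ are the means over the two mouths. Each $c_e$ contains a term $T^{-2}$. By \eqref{res} and $c_e\ge T^{-2}$, these terms contribute $O(NT^{-1}\norm{\nabla u}_2)$ in total. In the remaining terms we replace the means over the mouths by means over the sets $U_j$. Indeed, applying \eqref{poinc} and \eqref{adj} along the tree $S_j$, we get $|u_\Sigma-u_{U_j}|\lesssim N\norm{\nabla u}_2$ for every mouth $\Sigma\subset U_j$. Since $\sum_jq_{ij}\le K$, it follows that
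\begin{equation}\label{key}
\frac T{m_N}\int\nabla h_i\cdot\nabla u\,d\mu=\sum_{j\ne i}q_{ij}(u_{U_i}-u_{U_j})+O(K^2\norm{\nabla u}_2).
\end{equation}

Now take $u_\tau=e^{-\tau T\Delta}\one_{U_l}$. Then $0\le u_\tau\le1$ and
\begin{equation}\label{energy}
\norm{u_\tau}_2^2+2T\int_0^\tau\norm{\nabla u_s}_2^2\,ds=\mu(U_l)\lesssim N.
\end{equation}
Put $y_i(\tau)=m_N^{-1}\int u_\tau h_i\,d\mu$. By \eqref{vol}, \eqref{hi} and \eqref{energy}, the three quantities
\[
y_i(\tau),\qquad m_N^{-1}\langle u_\tau,\one_{U_i}\rangle,\qquad(u_\tau)_{U_i}
\]
differ by $O(KT^{-1/2})$. Therefore \eqref{key} yields, for $\tau>0$,
\[
y'=-Qy+g,\qquad\norm{g(\tau)}_\infty\lesssim K^2\big(\norm{\nabla u_\tau}_2+T^{-1/2}\big),
\]
and $y(0)=\one_{\{l\}}+O(KT^{-1/2})$. The semigroup $e^{-\tau Q}$ contracts $\ell^\infty$. By Duhamel's formula, the Cauchy--Schwarz inequality and \eqref{energy},
\[
\norm{y(\tau)-e^{-\tau Q}\one_{\{l\}}}_\infty\lesssim KT^{-1/2}+K^2\big((\tau N)^{1/2}+\tau\big)T^{-1/2}.
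\]
This proves the proposition.
\end{proof}

We also need to control a function on the block by its values outside.

\begin{lem}\label{outer}
Assume that the outer neck is attached at the centre $z$ of a flat ball of radius $2\delta$. Let $W$ be the union of the outer half of its collar and the annulus $\{\delta\le|x-z|\le2\delta\}$. Then
\[
\norm f_{L^2(\Omega)}^2\lesssim T^{n+4}\big(\norm{\nabla f}_{L^2(\Omega\cup W)}^2+\norm f_{L^2(W)}^2\big).
\]
\end{lem}

\begin{proof}
Let $\Sigma$ be the mouth $\{|x-z|=\delta\}$. The trace inequality on the annulus gives $|f_\Sigma|\lesssim\norm f_{H^1(W)}$. Every cell $P$ is reached from $\Sigma$ through at most $nN$ necks of conductance at least $T^{-2}$. By \eqref{res}, \eqref{poinc} and \eqref{adj},
\[
|f_P-f_\Sigma|\lesssim NT\norm{\nabla f}_{L^2(\Omega\cup W)}.
\]
We sum over the $N^n$ cells, using \eqref{poinc} and $N\le T$.
\end{proof}

\section{A universal manifold}

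In this section we prove Theorem \ref{main}.

\subsection{Construction of the manifold}\label{constr}
We choose inductively chains $Q_k$ and numbers $T_k\ge C_1K_k$, where $N_k$ and $K_k$ denote the parameters of $Q_k$.
\begin{itemize}
\item For even $k$, the chains $Q_k$ run through all rational chains, each one occurring infinitely often, and $T_k\ge k^2K_k^6$.
\item For odd $k$, $Q_k$ is the chain on the cube $\{0,1\}^{D_k}$ in which each coordinate flips at rate $1/2$. Here $N_k=2^{D_k}$, and $T_k=N_k^{10}$.
\end{itemize}
The odd indices are used only for Theorem \ref{time}. Put $\kappa=(n+2)(n+4)/2$, and choose $\ell_k\ge1$ with
\begin{equation}\label{ell}
\theta(\ell_k^2)=T_k^\kappa.
\end{equation}
Since $\theta(t)\le1+t$ and $\kappa>17$, we have $\ell_k\ge T_k^8$. Put $R_k=N_k\ell_k$. At each step we take $T_k$, or $D_k$, so large that $\ell_k\ge10R_{k-1}$.

Let $\Omega_k$ be the block associated with $(Q_k,T_k)$, dilated by the factor $\ell_k$. We attach it by its outer neck to $\R^n$ at the point $z_k=(R_k,0,\dots,0)$. The balls $B(z_k,2\delta\ell_k)$ are disjoint. The resulting manifold is $M$. We denote by $E$ what remains of $\R^n$ after cutting along the outer waists. We call $E$ and the dilated cells the \emph{pieces} of $M$.

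\subsection{Volume growth and bounded geometry}
Let $d_P$ be the intrinsic distance of a piece $P$. A segment which crosses a hole can be replaced by an arc on the boundary of the hole, so $d_P$ is comparable to the flat distance. The doubles of the holes are disjoint, so $d_P$-balls of radius $r\lesssim\operatorname{diam}P$ have volume $\simeq r^n$.

\emph{Lower bound.} For $x\in E$, we already have $V(x,r)\gtrsim r^n$. The same is true for $x\in\Omega_k$ and $r\lesssim\ell_k$. The cells of $\Omega_k$ have diameter $O(\ell_k)$, so for $C\ell_k\le r\lesssim R_k$ the ball $B(x,r)$ contains $\gtrsim(r/\ell_k)^n$ cells. For $r\ge CR_k$, it contains a $d_E$-ball of radius $r/2$. Hence $V(x,r)\gtrsim r^n$ in all cases.

\emph{Upper bound.} We use two observations.
\begin{itemize}
\item[(a)] Two distinct waists of $\Omega_k$ are at distance at least $\delta\ell_k$, because their collars are disjoint.
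\item[(b)] If a path leaves a piece and comes back through the same waist, the excursion can be replaced by an arc on the waist which is longer by at most a constant factor. Indeed, if the excursion stays in the collar, we project it by $(r,\omega)\mapsto(0,\omega)$. Otherwise its length is at least $\delta\ell_k/2$, which dominates the diameter of the waist up to a constant.
\end{itemize}
An excursion from $E$ always comes back through the same waist. By (a), an excursion from a cell $P$ which does not do so has length $\gtrsim\operatorname{diam}P$. Therefore $d\simeq d_P$ on every piece, and
\[
\mu(B(x,r)\cap P)\lesssim\min(r,\operatorname{diam}P)^n.
\]
By (a) again, the cells of $\Omega_k$ which meet $B(x,r)$ are at mutual lattice distance $O(1+r/\ell_k)$. It follows that
\[
\mu(B(x,r)\cap\Omega_k)\lesssim\min(r,R_k)^n.
\]
Finally $d(\Omega_k,\Omega_l)\gtrsim R_k$ for $l<k$, so $B(x,r)$ meets at most one block with $R_k\ge Cr$. Since $R_k\ge10R_{k-1}$, summation gives $V(x,r)\lesssim r^n$.

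The same estimates show that a bounded set meets finitely many blocks and a bounded part of $E$. Hence $M$ is complete. The necks of $\Omega_k$ have radius $\gtrsim\ell_kT_k^{-2}\ge1$, so the curvature is bounded. Together with $V(x,1)\gtrsim1$, this bounds the injectivity radius from below \cite{CGT82}.

\subsection{The heat kernel estimate}
For $r>0$, let $\Lambda(r)$ be the largest of $1$ and the numbers $T_k^{n+4}$ with $\ell_k<r$. We claim that
\begin{equation}\label{gnash}
\norm f_2^2\le C\Lambda(r)\big(r^2\norm{\nabla f}_2^2+r^{-n}\norm f_1^2\big),\qquad f\in H^1(M)\cap L^1(M).
\end{equation}
On $E$ and on the cells of the blocks with $\ell_k\ge r$, we use \eqref{nash} after scaling, and we add up the results. If $\ell_k<r$, Lemma \ref{outer} gives
\[
\norm f_{L^2(\Omega_k)}^2\lesssim\Lambda(r)\big(r^2\norm{\nabla f}_{L^2(\Omega_k\cup W_k)}^2+\norm f_{L^2(W_k)}^2\big).
\]
The sets $W_k$ are disjoint subsets of $E$, and $\norm f_{L^2(E)}$ has just been estimated. This proves \eqref{gnash}.

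We now follow Nash's argument. Fix $x\in M$ and $t>0$, and put $\Lambda=\Lambda(\sqrt t)$. The function $y(s)=\norm{p_s(\cdot,x)}_2^2=p_{2s}(x,x)$ is non-increasing, and \eqref{gnash} gives
\[
y(s)\le C\Lambda\big(-r^2y'(s)+r^{-n}\big),\qquad0<r\le\sqrt t.
\]
Suppose that $y(t)>2C\Lambda t^{-n/2}$. Then for every $s\le t$ we may take $r=(2C\Lambda/y(s))^{1/n}$, which leads to $-y'\gtrsim\Lambda^{-1-2/n}y^{1+2/n}$. Integrating, we obtain
\[
y(t)\lesssim\Lambda^{1+n/2}t^{-n/2}.
\]
This bound is obvious in the opposite case. By \eqref{ell}, $\Lambda^{1+n/2}\le\theta(t)$. Thus $p_s(x,x)\lesssim\theta(t)s^{-n/2}$ for all $s\le t$, and Lemma \ref{Gr} yields \eqref{UEt}.

\subsection{Universality}
Put $t_k=T_k\ell_k^2$, and let $U_{i,k}\subset\Omega_k$ be the dilated sets $U_i$. Proposition \ref{block}, applied to $M$ with its distances divided by $\ell_k$, gives
\begin{equation}\label{scaled}
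\Big|\frac{\langle e^{-\tau t_k\Delta}\one_{U_{l,k}},\one_{U_{i,k}}\rangle}{m_{N_k}\ell_k^n}-e^{-\tau Q_k}(i,l)\Big|\lesssim K_k^3(1+\tau)T_k^{-1/2}.
\end{equation}
For even $k$ the right-hand side is at most $(1+\tau)/k$.

Let $L$ and $(A_i)$ be given. For $\eta>0$, take $Q$, $(I_i)$ and $\lambda$ from Lemma \ref{approx}, and take an even $k$ with $Q_k=Q$. Put
\[
A_{i,k}=\bigcup_{a\in I_i}U_{a,k},\qquad v_k=m_{N_k}\ell_k^n/\lambda.
\]
If $k$ is large enough, then by \eqref{scaled} the two pairings in \eqref{limit} differ by at most $2\eta$ for $\tau\le1/\eta$. Letting $\eta\to0$, we obtain \eqref{limit} along a subsequence. The proof of Theorem \ref{main} is complete.\qed

\section{Applications to the $L^p$ theory of the Laplacian}

\subsection{Spectral multipliers}
Universality gives the following transference principle.

\begin{prop}\label{transf}
Let $M$ be universal, $L$ a symmetric Markov generator and $1\le p<\infty$. Let $F$ be bounded on $[0,\infty)$ and continuous on $(0,\infty)$. Assume that $L$ is injective or that $F$ is continuous at $0$. Then
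\[
\norm{F(L)}_{p\to p}\le\limsup_{t\to\infty}\norm{F(t\Delta)}_{p\to p}.
\]
\end{prop}

\begin{proof}
Let $f=\sum\alpha_i\one_{A_i}$ and $g=\sum\beta_i\one_{A_i}$ be simple functions. Define $f_k$ and $g_k$ on $M$ by replacing $A_i$ with $A_{i,k}$. By \eqref{limit}, the Laplace transform of the spectral measure of $v_k^{-1/2}f_k$ for $t_k\Delta$ converges, at every $\tau\ge0$, to that of the spectral measure of $f$ for $L$. By the continuity theorem these measures converge weakly, and $F$ is continuous almost everywhere for the limit. Polarization gives
\[
v_k^{-1}\langle F(t_k\Delta)f_k,g_k\rangle\to\langle F(L)f,g\rangle.
\]
The case $\tau=0$ of \eqref{limit} shows that $v_k^{-1}\norm{f_k}_p\norm{g_k}_{p'}\to\norm f_p\norm g_{p'}$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
We apply the argument of Clerc and Stein \cite{CS74} to Brownian motion with drift. Let $L=-\partial_x^2-2\partial_x$ on $L^2(\R,e^{2x}dx)$. This is a symmetric Markov generator, and the unitary map $f\mapsto e^xf$ turns it into $1-\partial_x^2$ on $L^2(\R,dx)$. In particular $L$ is injective.

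Fix $\sigma>0$. Let $\Phi$ be the Fourier multiplier on $\R$ with symbol $\varphi(\xi)=F(\sigma(1+\xi^2))$, and put $a=2/p-1$. Proposition \ref{transf}, applied to $\sigma L$, states that
\[
\norm{e^{ax}\Phi g}_{L^p(dx)}\le B\norm{e^{ax}g}_{L^p(dx)},\qquad g\in C_c^\infty(\R).
\]
The operator $e^{ax}\Phi e^{-ax}$ commutes with translations, so the same inequality holds in $L^2(dx)$. Since $\varphi$ is even, it also holds with $-a$ in place of $a$. By interpolation with change of measure,
\begin{equation}\label{weighted}
\norm{e^{bx}\Phi g}_{L^2(dx)}\le B\norm{e^{bx}g}_{L^2(dx)},\qquad|b|\le|a|.
\end{equation}
Thus $\varphi\widehat g$ extends holomorphically to the strip $|\operatorname{Im}\xi|<|a|$. We can choose $g$ so that $\widehat g$ does not vanish at a given point, so $\varphi$ itself extends to the strip. By \eqref{weighted} and Plancherel's theorem, $|\varphi|\le B$ there.

The extension is even. Hence $F|_{[\sigma,\infty)}$ has a holomorphic extension, bounded by $B$, to $\sigma\mathcal P$, where
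\[
\mathcal P=\{1+\xi^2:|\operatorname{Im}\xi|<|a|\}=\Big\{x+iy:x>1-a^2+\frac{y^2}{4a^2}\Big\}.
\]
The intersection of two sets $\sigma\mathcal P$ is convex and contains a half-line on which both extensions equal $F$. So the extensions agree. The supremum of $|\arg z|$ on $\mathcal P$ is $\arcsin|a|=\phi_p$, and therefore the sets $\sigma\mathcal P$ fill the sector $\{|\arg z|<\phi_p\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), note that $\norm{(t\Delta)^{i\gamma}}_{p\to p}$ does not depend on $t$, and that the supremum of $|z^{i\gamma}|$ on the sector is $e^{\phi_p|\gamma|}$. For (2) and (3), the functions in question have no bounded holomorphic extension to the sector.

For (4), consider the Fr\'echet space of smooth functions on $(0,\infty)$ with the seminorms in \eqref{Mik}, and put $F(0)=0$. For $p\ne2$ and $B>0$, the set $\{F:\norm{F(\Delta)}_{p\to p}\le B\}$ is closed, convex and symmetric. If it had an interior point, $\norm{F(\Delta)}_{p\to p}$ would be controlled by finitely many seminorms. Then $\norm{\Delta^{i\gamma}}_{p\to p}$ would grow polynomially in $\gamma$, contrary to (1). By Baire's theorem, some $F(\Delta)$ is unbounded on $L^{2-1/j}$ for every $j\ge2$. By duality and interpolation, it is unbounded on every $L^p$ with $p\ne2$.
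\end{proof}

\subsection{The heat maximal operator}
We first give a counterexample on a finite set. The idea of storing mass in a part of the space of tiny measure, and releasing it later, comes from the discrete time counterexamples of Ornstein \cite{Or68} and Tao \cite{Tao15}.

\begin{lem}\label{finite}
There is $c>0$ with the following property. For every $D\ge1$ there are a symmetric Markov generator $L$ on a finite set $(X,\nu)$, a function $f\ge0$, a set $X_1\subset X$ and times $\tau(x)$ such that
\[
\nu(X_1)\ge\tfrac12\norm f_1,\qquad e^{-\tau(x)L}f(x)\ge cD\quad\text{for }x\in X_1.
\]
\end{lem}

\begin{proof}
Consider $X_0=\{0,1\}^D$ with the counting measure, and resample the $j$-th coordinate at rate $4^j$. The transition probabilities are
\[
\pi_s(y,x)=\prod_{j=1}^D\tfrac12\big(1\pm e^{-4^js}\big),
\]
with the sign $+$ exactly when $x_j=y_j$. Put $\tau(x)=1+\sum_j4^{-j}x_j$.

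Suppose that $x_j=1$. There are $2^{D-j}$ points $y$ whose first disagreement with $x$ is in the $j$-th coordinate. For each of them, $s=\tau(x)-\tau(y)$ lies in $[\frac234^{-j},\frac434^{-j}]$. In $\pi_s(y,x)$, a factor of index $i<j$ is at least $e^{-4^is/2}$, and a factor of index $i\ge j$ is at least $\frac12(1-\exp(-\frac234^{i-j}))$. Hence $\pi_s(y,x)\ge c_12^{j-D}$ with an absolute constant $c_1>0$, and
\begin{equation}\label{sources}
\sum_{y:\,\tau(y)<\tau(x)}\pi_{\tau(x)-\tau(y)}(y,x)\ge c_1\sum_jx_j.
\end{equation}

We now arrange for a unit mass to arrive at each $y$ at a time close to $\tau(y)$. For $y\in X_0$, add states $(y,1),\dots,(y,H)$, and write $(y,H+1)=y$. Give $(y,i)$ the mass $\eps^{H+1-i}$. Let the process jump from $(y,i)$ to $(y,i+1)$ at rate $H/\tau(y)$, and back at rate $\eps H/\tau(y)$. The enlarged process $Z$ is reversible; let $L$ be its generator. Let $f=\eps^{-H}$ at the states $(y,1)$ and $f=0$ elsewhere. Then $\norm f_1=2^D$ and, by reversibility,
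\[
e^{-\tau L}f(x)=\sum_{y\in X_0}\mathbb P_{(y,1)}(Z_\tau=x),\qquad x\in X_0.
\]
In the limit $\eps\to0$, the process started at $(y,1)$ reaches $y$ after a sum of $H$ independent exponential times of mean $\tau(y)/H$, and it then moves according to $\pi$. As $H\to\infty$, this sum tends to $\tau(y)$ in probability. So, if $H$ is large and then $\eps$ is small, \eqref{sources} gives $e^{-\tau(x)L}f(x)\ge\frac12c_1\sum_jx_j$ for all $x\in X_0$. We take $X_1=\{x\in X_0:\sum_jx_j\ge D/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Apply Definition \ref{univ} to the generator of Lemma \ref{finite} and to the family of all singletons of $X$. For a function $g$ on $X$, write $g_k=\sum_xg(x)\one_{A_{x,k}}$. Expanding the square and using \eqref{limit} at the times $2\tau$, $\tau$ and $0$, we find that
\[
v_k^{-1}\norm{e^{-\tau t_k\Delta}f_k-(e^{-\tau L}f)_k}_2^2\to0.
\]
Hence, for each $x\in X_1$, we have $e^{-\tau(x)t_k\Delta}f_k>cD/2$ on $A_{x,k}$ outside a set of measure $o(v_k)$. It follows that
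\[
\mu\Big(\Big\{\sup_{t>0}e^{-t\Delta}f_k>cD/2\Big\}\Big)\ge\big(\tfrac12-o(1)\big)\norm{f_k}_1.
\]
The weak type $(1,1)$ constant is therefore at least $cD/4$, and $D$ is arbitrary.
\end{proof}

\subsection{The time derivative on $L^1$}

\begin{proof}[Proof of Theorem \ref{time}]
(1) It suffices to estimate $\int t|\partial_tp_t(x,y)|\,d\mu(x)$ uniformly in $y$. Write $d=d(x,y)$. For $t\le s\le2t$, Lemma \ref{Gr} and the spectral theorem give respectively
\[
p_s(x,y)\lesssim\Theta t^{-n/2}e^{-d^2/(10t)},\qquad|\partial_s^2p_s(x,y)|\lesssim\Theta t^{-2-n/2}.
\]
Taylor's formula with the increment $te^{-d^2/(20t)}$ yields
\[
t|\partial_tp_t(x,y)|\lesssim\Theta t^{-n/2}e^{-d^2/(20t)}.
\]
Define $p\in(1,2)$ by $p'=2+\log\Theta$, and let $B=B(y,\sqrt{40p't})$. Outside $B$, the last bound is at most $t^{-n/2}e^{-d^2/(40t)}$, whose integral is $O(1)$ by the volume assumption. On $B$, we write
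\[
\partial_tp_t(\cdot,y)=-\Delta e^{-t\Delta/2}p_{t/2}(\cdot,y).
\]
Since $\norm{p_{t/2}(\cdot,y)}_1\le1$, H\"older's inequality and Lemma \ref{LP} give
\[
\int_Bt|\partial_tp_t(x,y)|\,d\mu(x)\lesssim\sqrt{p'}\,\big(\mu(B)\norm{p_{t/2}(\cdot,y)}_\infty\big)^{1/p'}\le\sqrt{p'}\,\big(C(p')^{n/2}\Theta\big)^{1/p'}\lesssim\sqrt{p'}.
\]

(2) Let $M$ be the manifold of Section \ref{constr}. The upper bound follows from (1) with $\Theta=C\theta(2t)$, because $\theta(2t)\le\theta(t)^2$ for $t\ge2$.

For the lower bound, let $k$ be odd and large, and write $D=D_k$ and $N=N_k$. Under $e^{-\tau Q_k}(\cdot,0)$, the $D$ coordinates are independent and equal $1$ with probability $(1-e^{-\tau})/2$. Put $\tau'=1+D^{-1/2}$. Between $\tau=1$ and $\tau=\tau'$, the mean of their sum moves by an amount $\simeq\sqrt D$, and its standard deviation is $\simeq\sqrt D$. By the central limit theorem,
\[
\sum_i|e^{-Q_k}(i,0)-e^{-\tau'Q_k}(i,0)|\ge c>0.
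\]
The error in \eqref{scaled} is $O(N^{-2})$ for each of the $N$ entries. Hence, for $f=\one_{U_{0,k}}$ and by \eqref{vol},
\[
\norm f_1\lesssim\norm{e^{-t_k\Delta}f-e^{-\tau't_k\Delta}f}_1\le D^{-1/2}\,t_k\norm{\Delta e^{-t_k\Delta}}_{1\to1}\norm f_1.
\]
Finally $t_k=T_k\ell_k^2\le\ell_k^4$, so \eqref{ell} gives $\theta(t_k)\le\theta(\ell_k^2)^2=2^{20\kappa D}$. Therefore
\[
t_k\norm{\Delta e^{-t_k\Delta}}_{1\to1}\gtrsim\sqrt D\gtrsim\sqrt{\log\theta(t_k)}.\qedhere
\]
\end{proof}

\end{document}
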